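# The Painlevé I hierarchy is irreducible and its transcendents are algebraically independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every member of the Painlevé I hierarchy is strongly minimal, for all values of its parameters. In particular, no solution of the member of order $2g$ can be obtained from linear equations, abelian functions and differential equations of order less than $2g$. We also prove that there are no algebraic relations between distinct solutions, of one member or of different members. For $g=1$ these are theorems of Nishioka and Umemura.

## 1. Introduction

Define homogeneous differential polynomials $L_n[u]$ by
$$L_0=1,\qquad L_{n+1}'=\tfrac14L_n'''+uL_n'+\tfrac12u'L_n .$$
Thus $L_1=u/2$ and $L_2=(u''+3u^2)/8$. For $g\ge1$ and $t\in\mathbb C^{g-1}$, the $g$-th member of the Painlevé I hierarchy, or $(2,2g+1)$ string equation, is
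$$L_{g+1}[u]+\sum_{n=1}^{g-1}t_nL_n[u]+\frac x2=0.\tag{$P_{g,t}$}$$
It has order $2g$. Alameddine, Hayford and Marchal [1] identify its isomonodromic and KdV constructions. In their notation $L_n=R_{2n-1}$ and $t_n=\frac{2n+1}2s_{2n+1}$.

The basic question about such equations, going back to Painlevé, is whether they define new functions. We answer it for the whole hierarchy. Solutions are taken in arbitrary differential field extensions of $\mathbb C(x)$.

**Theorem A (strong minimality).** *Let $K\supseteq\mathbb C(x)$ be a differential field, and let $u$ solve $(P_{g,t})$ in an extension of $K$. Then either $u$ is algebraic over $K$, or $u,u',\dots,u^{(2g-1)}$ are algebraically independent over $K$. For $K=\mathbb C(x)$ the second alternative always holds.*

**Theorem B (algebraic independence).** *Let $w_1,\dots,w_n$ be distinct solutions of members of the hierarchy, of orders $2g_1,\dots,2g_n$ and with arbitrary parameters. Then the elements $w_i^{(k)}$, for $1\le i\le n$ and $0\le k<2g_i$, are algebraically independent over $\mathbb C(x)$.*

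**Corollary C (irreducibility).** *Let $\mathbb C(x)=K_0\subset\dots\subset K_r$ be differential fields. Suppose that each step is strongly normal (for example, Picard–Vessiot) or has transcendence degree less than $2g$. Then $K_r$ contains no solution of $(P_{g,t})$.*

**Previous results.** For $g=1$, Theorem A and Corollary C are due to Nishioka [15] and Umemura [24], and Theorem B is due to Nishioka [16]. For the other second-order Painlevé equations see Nagloo–Pillay [14], and the recent classification of relations in the second Painlevé family by Eagles–Nagloo [8].

In higher order, Shimomura [23] proved that meromorphic solutions of the first hierarchy are transcendental. Kudryashov [11] studied the dependence of fourth-order transcendents on the constants of integration. Christov–Georgiev [6] proved Liouville non-integrability for some other higher-order Painlevé equations. To my knowledge, neither Theorem A, even with $K=\mathbb C(x)$, nor Theorem B was known for any $g\ge2$.

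**Method.** In order two, it suffices to exclude algebraic solutions and invariant hypersurfaces. In order $2g$ one must exclude invariant subvarieties of every codimension. As $x\to\infty$ the equation degenerates to an integrable system, which has an equilibrium. We show that:

1. the frequencies of the equilibrium are linearly independent over $\mathbb Q$ (§3);
2. every invariant variety reaches the equilibrium, by an algebraic form of Whitham averaging and Bott's vanishing theorem (§4);
3. transport along solitons forces an invariant variety of intermediate dimension to be singular there (§5).

A minimal invariant variety is smooth, so this settles the case $K=\mathbb C(x)$. Model theory then gives the general statements (§6). The use of Puiseux solutions to compare interalgebraic transcendents in §6 also appears in [8].

## 2. Preliminaries

A subvariety is *invariant* under a derivation if its ideal is stable. Components of invariant varieties are invariant, and derivations lift to normalizations [22].

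### 2.1. The Lax equations and their leading part

The equation defines a derivation $D={}'$ of $R=\mathbb C[x,u_0,\dots,u_{2g-1}]$, where $u_k=u^{(k)}$. Put $t_g=0$, $t_{g+1}=1$, and
$$b=\sum_{n=1}^{g+1}t_n\sum_{k<n}L_k\lambda^{n-1-k}=\sum_{i=0}^gb_i\lambda^{g-i},\qquad a=-\tfrac12b',\qquad c=(\lambda-u)b-\tfrac12b''.$$
Then $b_0=1$, $b_1=u/2$, and
$$a'=c-(\lambda-u)b,\qquad b'=-2a,\qquad c'=2(\lambda-u)a+1.\tag{1}$$
Let $h=a^2+bc$, and let $H_i$ be its coefficient of $\lambda^{g-i}$. The coefficients of $h$ in degrees above $g$ are constants, and (see [1, §4])
$$H_0=x,\qquad H_i'=b_i\quad(0\le i\le g).\tag{2}$$

Give $u_k,x,\lambda$ the weights $k+2,\ 2g+2,\ 2$. The top-weight parts of $a,b,c$ identify $\operatorname{Spec}\operatorname{gr}R$ with the space
$$\mathcal M=\{(a,b,c):\ \deg a<g,\ \ b,c\text{ monic of degrees }g,g+1,\ \ a^2+bc=\lambda^{2g+1}+O(\lambda^g)\}.$$
The top-weight part of $D$ is a vector field $X$ of weight one. It is given by (1) without the term $+1$. It is tangent to the fibres of the $\mathbb C^*$-equivariant map $\pi=(H_0,\dots,H_g):\mathcal M\to B=\mathbb C^{g+1}$. We identify points of $B$ with polynomials $h$.

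Let $C_h$ be the integral curve $y^2=h(\lambda)$, completed by a smooth point at infinity. We use the following standard facts. They hold for singular $C_h$ as well; see [2, 4, 13] and [21, §§6, 8].

* **(J1)** Rank one torsion-free sheaves of Euler characteristic zero on the curves $C_h$ have a fine moduli space $\pi:\bar J\to B$, projective over $B$. The direct image under $\lambda$ of a universal sheaf is a rank two bundle $E$ on $\bar J\times\mathbb P^1$. Let $\Theta$ be the divisor of sheaves with a nonzero section. The action of $y$ on $E$ identifies $\bar J\setminus\Theta$ with $\mathcal M$.
* **(J2)** The generalized Jacobian $J_h$ acts on $\bar J_h$. Its Lie algebra has a basis $X_1=X,X_2,\dots,X_g$ acting by the KdV flows, $X_iu=2Xb_i$. The flow of $X$ is tensor product with the line bundles that are trivialized on the affine curve and have transition function $\exp(s\lambda^{1/2})$ at infinity.
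* **(J3)** No orbit of $X$ lies in $\Theta$. Along each orbit, $u$ is twice the second logarithmic derivative of an entire function that vanishes exactly where the orbit meets $\Theta$.

### 2.2. The equilibrium

Let $\gamma_n=4^{-n}\binom{2n}n$, the coefficient of $u^n$ in $L_n$. At a zero of $X$ with $u=e$ we have
$$a=0,\qquad b=r(\lambda):=\sum_{n=0}^g\gamma_ne^n\lambda^{g-n},\qquad c=(\lambda-e)r,\qquad H_0=-2\gamma_{g+1}e^{g+1}.$$
So the zeros other than the origin form one $\mathbb C^*$-orbit. Fix such a zero $\mathbf p$ in $\mathcal M_1=\{H_0=1\}$.

Since $r$ is the polynomial part of $\lambda^{g+1/2}(\lambda-e)^{-1/2}$, we have $r(e+ez)=e^gP(z)$, where
$$P(z)=\sum_{i=0}^g\binom{g+1/2}{i}z^{g-i}=\sum_{n=0}^g\gamma_n(z+1)^{g-n}.\tag{3}$$
Let $z_1,\dots,z_g$ be the roots of $P$. They are nonzero, and distinct by §3. Put $\kappa_j=\sqrt{ez_j}$ and $\lambda_j=e+\kappa_j^2$.

A tangent vector to $\mathcal M_1$ at $\mathbf p$ satisfies $\dot h=r\,(\dot c+(\lambda-e)\dot b)$ and $\deg\dot h<g$. Hence
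$$\dot h=0,\qquad \dot c=-(\lambda-e)\dot b.\tag{4}$$
By (1), the linear forms $\dot a(\lambda_j)\mp\kappa_j\dot b(\lambda_j)$ diagonalize the linearization of $X$, with eigenvalues $\pm2\kappa_j$. Their product is the quadratic part of $h(\lambda_j)$.

### 2.3. Puiseux solutions

Let $\mathbb K=\bigcup_N\mathbb C((x^{-1/N}))$. This field is algebraically closed. Every linear differential operator over it is a product of first-order operators [19, Ch. 3]. Let $\Phi_t(u)=\sum_{n=1}^{g+1}t_n\gamma_nu^n$.

**Lemma 1.** *The equation $(P_{g,t})$ has exactly $g+1$ solutions in $\mathbb K$. None is algebraic over $\mathbb C(x)$.*

*Proof.* Differentiation lowers exponents of $x$. So a solution must be unbounded, and its leading term is $ex^{1/(g+1)}$ with $2\gamma_{g+1}e^{g+1}=-1$. At such a series, the linearized operator is multiplication by a nonzero multiple of $x^{g/(g+1)}$, up to smaller terms. Successive approximation gives exactly one solution for each $e$. These solutions are conjugate over $\mathbb C((1/x))$.

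The recursion for $L_n$ gives
$$L_n=\gamma_n\Big(u^n+\tfrac{n(n-1)}6u^{n-2}u''+\tfrac{n(n-1)(n-2)}{12}u^{n-3}u'^2+\cdots\Big),$$
where the omitted terms contain at least four derivatives. So each solution equals a root of $\Phi_t(u)+x/2$, plus $\frac g{12(g+1)}x^{-2}+o(x^{-2})$. These roots sum to zero. The sum of all $g+1$ solutions is therefore
$$T=\tfrac g{12}x^{-2}+o(x^{-2}).$$

Suppose that one solution is algebraic. Then its conjugates are exactly these solutions. So $T$ is rational, and it has no residues because $u=2H_1'$.

Suppose a branch has a pole $\beta(x-x_0)^{-m}$ at a finite point. If $m>2$ the term $u^{g+1}$ cannot cancel, and if $m<2$ the term $u^{(2g)}$ cannot. For $m=2$, the recursion shows that the leading coefficient of $L_{g+1}$ is a nonzero multiple of $\prod_{n=0}^g(\beta+n(n+1))$. So $\beta<0$. Hence $T=-\sum N_i(x-x_i)^{-2}$ with all $N_i\ge0$. This contradicts its expansion at infinity. ∎

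We write $\hat u$ for the solution whose leading coefficient is the value $e$ at $\mathbf p$.

## 3. Non-resonance

**Lemma 2.** *The numbers $\kappa_1,\dots,\kappa_g$ are linearly independent over $\mathbb Q$.*

*Proof.* We use Newton polygons, in the style of Coleman [7].

*Step 1: $P$ is irreducible over $\mathbb Q$.* Let $p=2k+1$ be a prime with $g<p\le2g+1$, and put $l=g-k\le k$. Then $v_p\binom{g+1/2}i$ is $0$ for $i\le l$ and $1$ for $l<i\le g$. Also $v_p(\gamma_n)$ is $0$ for $n\le k$ and $1$ for $k<n\le g$.

By (3), there are $k$ roots with $v_p(z)=1/k$ and $l$ roots with $v_p(z+1)=1/l$. So the irreducible factors of $P$ over $\mathbb Q_p$ have degrees $k$ and $l$, and they define tame extensions.

If $g\le3$, take $p=2g+1$. If $g\ge4$, there are two such primes: use $5$ and $7$ for $g=4$, and otherwise Ramanujan's theorem that $(y/2,y]$ contains two primes for $y\ge11$ [20]. Two primes give incompatible factor degrees, so $P$ is irreducible.

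Join distinct roots $z,z'$ by an edge if $zz'$ is a square in $\mathbb Q(z,z')$. By Galois symmetry, all components of this graph have the same size $m$, and $m\mid g$.

*Step 2: $m$ is odd.* We may assume that $g$ is even. Choose $p\equiv3\pmod4$ in $(g,2g+1]$. Such a prime exists by Breusch's theorem [5] for $g\ge7$, and by inspection for $g=2,4,6$. Then $k$ and $l$ are odd.

If $v_p(z)=1/k$ and $v_p(z')=0$, then $\mathbb Q_p(z,z')$ has odd ramification index. So $zz'$ is not a square in it. The $k$ roots of the first kind are therefore a union of components, and $m\mid k$.

*Step 3: $m=1$.* We have $v_2\binom{g+1/2}i=s_2(i)-2i$, where $s_2$ is the binary digit sum. So for each power $2^s$ in the binary expansion of $g$, exactly $2^s$ roots have valuation $2^{-s}-2$. Call them roots of type $s$.

Let $F$ be the maximal tame extension of $\mathbb Q_2$. Its absolute Galois group $\Gamma$ is a pro-$2$ group, and its value group is $\mathbb Z_{(2)}$. The roots of type $s$ form one $\Gamma$-orbit. Each of them generates an extension of degree $2^s$ with value group $2^{-s}\mathbb Z_{(2)}$.

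Let $C$ be a component, with stabilizer $\Gamma_C$. Since $m$ is odd, $\Gamma_C$ fixes some $z_0\in C$, say of type $s_0$. Let $z$ be a neighbour of $z_0$, of type $s$. The stabilizer of $z$ lies in $\Gamma_C$, so $z_0\in F(z)$ and $s\ge s_0$. If $s>s_0$, then $2^sv_2(zz_0)$ is odd, and $zz_0$ is not a square in $F(z)$. Hence $s=s_0$ and $F(z)=F(z_0)$. In particular $\Gamma_C$ fixes $z$ too.

By connectedness, all of $C$ has type $s_0$. The translates of $C$ partition the roots of that type. So $m\mid2^{s_0}$, and $m=1$.

*Step 4.* Let $\Pi$ be the orthogonal projection of $\mathbb Q^g$ onto the space of relations among the $\sqrt{z_j}$. The Galois group acts by signed permutations, which commute with $\Pi$. Let $i\ne j$. Since the graph has no edges, some automorphism fixes one of $\sqrt{z_i},\sqrt{z_j}$ and negates the other. Thus $\Pi_{ij}=0$. So $\Pi$ is diagonal, and it vanishes because no $z_j$ is zero. ∎

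## 4. Every invariant variety reaches the equilibrium

Fix $h\in B$, and let $G$ be the Zariski closure of $\exp(\mathbb CX)$ in $J_h$. Every nonempty closed $X$-invariant subvariety of $\bar J_h$ is $G$-stable, so it contains a closed $G$-orbit $Y$. We call such a $Y$ *minimal*. It is an abelian variety, on which $X$ is translation invariant with Zariski dense orbits. By (J3), $Y\cap\mathcal M$ is a dense affine open subset of $Y$. Hence every effective divisor with support $Y\cap\Theta$ is ample.

Let $\mu(Y)$ be the dimension of the span of $b_0,\dots,b_g$ in $\mathbb C(Y)/X\mathbb C(Y)$.

**Lemma 3.** $\mu(Y)\ge\dim Y+1$.

*Proof.* This is clear if $Y$ is a point. Otherwise $X$ is generically transverse to each component $\Theta_i$ of $Y\cap\Theta$. By (J3), along a general orbit crossing $\Theta_i$ at time $s=0$ we have $u=-2n_is^{-2}+O(1)$, with $n_i$ a positive integer. Let $\vartheta$ be a theta function of the ample divisor $\sum n_i\Theta_i$. Then $u-2X^2\log\vartheta$ is holomorphic on $Y$, hence constant.

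For $\xi=\sum\xi_iX_i\in\operatorname{Lie}G$, put $b_\xi=\sum\xi_ib_i$. By (J2), $b_\xi-X\xi\log\vartheta$ is killed by $X$, so it is constant.

Suppose that $b_\xi+C=X\phi$ with $C\in\mathbb C$ and $\phi\in\mathbb C(Y)$. Then $d(\phi-\xi\log\vartheta)$ is an $X$-invariant meromorphic form on $Y$, so it has constant coefficients. Thus the increment of $\xi\log\vartheta$ under a period $v$ depends $\mathbb C$-linearly on $v$. But the antilinear part of this increment is a nonzero multiple of $\langle\xi,v\rangle$, where $\langle\,,\rangle$ is the positive definite Hermitian form of $\vartheta$. Hence $\xi$ vanishes on $Y$.

If $\xi=0$, the same argument shows that $\phi$ is affine-linear and periodic, so $C=0$. Letting $\xi$ range over a complement of the stabilizer in $\operatorname{Lie}G$ proves the lemma. ∎

Now let $Z\subset\operatorname{Spec}R$ be nonempty, irreducible and $D$-invariant. Let $\mathcal Z\subset\mathcal M\times\mathbb C$ be the closure of $\{(\varepsilon\cdot z,\varepsilon):z\in Z,\ \varepsilon\neq0\}$, where the dot denotes the weighted action. Its fibre $W$ at $\varepsilon=0$ is an $X$-invariant cone.

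In the rescaled coordinates, $\varepsilon D$ is a polynomial derivation $\delta_0$. With $H_i$ and $b_i$ also rescaled, (2) gives
$$\delta_0\varepsilon=0,\qquad\delta_0\equiv X\pmod\varepsilon,\qquad\delta_0H_i=\hbar b_i,\qquad\hbar:=\varepsilon^{2g+3}.\tag{5}$$
Choose a component $W_1$ of $W$ for which $S=\overline{\pi(W_1)}$ has maximal dimension.

**Lemma 4 (averaging).** *For $h$ in a dense open $\mathbb C^*$-stable subset of $S$, every minimal $Y\subset\bar J_h$ with $Y\cap\mathcal M\subset W$ satisfies $\mu(Y)\le\dim S$.*

*Proof.* Substitute $\varepsilon=\tau^N$ and normalize $\mathcal Z$. For suitable $N$ the resulting variety $\mathcal Z'$ has a reduced special fibre $W'$. The map $W'\to W$ is finite and surjective, and $\delta_0$ lifts to $\mathcal Z'$. Write $\hbar=\tau^M$.

We first show that a regular function $\phi$ on $W'$ with $X\phi=0$ is locally constant on the fibres of $\pi$. By (J3) and the compactness of $\bar J_h$, some compact subset of $\mathcal M\cap\bar J_h$ meets every orbit in $\bar J_h$. An orbit meets $\Theta$ at a discrete set of complex times. So every point of $\mathcal M\cap\bar J_h$ can be moved to this compact set along an integral path inside $\mathcal M$. Integral paths lift to $W'$, since $W'\to W$ is proper. Thus $\phi$ is bounded on each fibre, and a bounded regular function is locally constant.

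Choose a transcendence basis $(H_i)_{i\in I}$ of $\mathbb C(S)$, and put $k_0=\mathbb C(H_i:i\in I)$. Invert the nonzero polynomials in these $H_i$ in $\mathcal O(\mathcal Z')$, and let $\mathcal R$ be the $\tau$-adic completion.

Let $k_1$ be the kernel of $X$ on $\mathcal R/\tau$. By the claim just proved and the maximality of $\dim S$, it is algebraic over $k_0$. It is therefore a finite étale $k_0$-algebra. By Hensel's lemma it lifts to a subalgebra of $\mathcal R$. By (5),
$$\delta_0f=\hbar\sum_{i\in I}\frac{\partial f}{\partial H_i}\,b_i\qquad(f\in k_1).$$

Fix $j$. We claim that for each $l\le M$,
$$H_j=f_0+\tau f_1+\dots+\tau^{l-1}f_{l-1}+\tau^l\phi_l,\qquad f_i\in k_1,\quad\phi_l\in\mathcal R.$$
Indeed, such an expression gives $\tau^l\delta_0\phi_l\in\hbar\mathcal R$. If $l<M$, it follows that $\phi_l\bmod\tau$ lies in $k_1$, which gives the next step.

Take $l=M$, apply $\delta_0$, divide by $\hbar$, and reduce modulo $\tau$. We obtain
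$$b_j=\sum_{i\in I}\frac{\partial f_0}{\partial H_i}\,b_i+X\phi_M .$$
These identities hold on $W'$ after inverting one polynomial in $(H_i)_{i\in I}$. If that polynomial is nonzero at $h$, restrict them to a component of the preimage of $Y\cap\mathcal M$ that dominates $Y$. The coefficients are first integrals, so they are constant there. Taking traces to $\mathbb C(Y)$ gives $\mu(Y)\le|I|$. This conclusion is unchanged by scaling $h$. ∎

**Proposition 5.** *The cone $W$ contains $\mathbf p$.*

*Proof.* By Lemmas 3 and 4, $\dim S=m+1$ with $m\ge0$.

*A family of minimal varieties.* Choose a countable algebraically closed field $k\subset\mathbb C$ over which the preceding data are defined. Let $h$ be a $k$-generic point of a component of a nonempty slice $S\cap\{H_i=1\}$. Choose a minimal $Y$, defined over $\overline{k(h)}$, in the closure of $W_1\cap\pi^{-1}(h)$. By Lemmas 3 and 4,
$$d:=\dim Y\le m.\tag{6}$$
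Let $\mathcal Y$ be the $k$-Zariski closure of $\mathbb C^*\cdot Y$ in $\bar J\setminus\pi^{-1}(0)$. It is invariant under $X$ and $\mathbb C^*$, and proper over $S\setminus0$. Its generic fibre is a finite union of conjugates of a rescaling of $Y$. Also $\mathcal Y\cap\mathcal M\subset W$.

By (J3), a zero of $X$ on $\mathcal Y$ lies in $\mathcal M$, and so in $\mathbb C^*\cdot\mathbf p$. It therefore suffices to find such a zero. Suppose that there is none.

*Bott vanishing.* Let $\widetilde{\mathcal Y}\to\mathcal Y$ be a functorial resolution [10, Ch. 3]. Both $X$ and the $\mathbb C^*$-action lift to it. The quotient $Q=\widetilde{\mathcal Y}/\mathbb C^*$ is a compact complex orbifold of dimension $m+d$. The field $X$ is vertical for $\pi$, and the Euler field is nowhere vertical. So $X$ defines a nonsingular foliation of $Q$ by curves.

Consider holomorphic bundles on $Q$ that have holomorphic partial connections along this foliation. Extend the partial connections to smooth $(1,0)$-connections. Their curvatures lie in the ideal generated by the conormal bundle, which has rank $m+d-1$. Hence every polynomial of degree $m+d$ in their Chern classes integrates to zero. This is Bott's vanishing theorem [3].

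We apply it to two bundles.

* The first is $\mathcal O(1)$, whose sections are the functions of weight one. Its class $\ell$ is pulled back from an ample class on the $m$-dimensional variety $(S\setminus0)/\mathbb C^*$.
* The second is $\operatorname{End}E|_{\lambda=0}$. The bundle $\operatorname{End}E$ does not depend on the choice of universal sheaf, so it is $\mathbb C^*$-equivariant. The line bundles in (J2) are trivialized over $\lambda=0$, compatibly with scaling. So the flow of $X$ lifts to $\operatorname{End}E|_{\lambda=0}$, and this gives the partial connection.

*The Chern class computation.* Put $\chi=c_2(\operatorname{End}E)$ on the $\mathbb P^1$-bundle $(\widetilde{\mathcal Y}\times\mathbb P^1)/\mathbb C^*\to Q$. Let $\theta\in H^2(Q)$ be its fibre integral. Let $\chi_0$ and $\chi_\infty$ be its restrictions to $\lambda=0$ and $\lambda=\infty$.

Since $\lambda$ is a meromorphic section of $\mathcal O(2)$, we have $\chi_0-\chi_\infty=2\ell\theta$. At $\lambda=\infty$, the bundle $E$ is an extension of two line bundles. They differ by the cotangent line of $C_h$ at infinity, which has weight $\pm1$. So $\chi_\infty=-\ell^2$. By (6) and Bott vanishing,
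$$2^d\int_Q\ell^m\theta^d=\int_Q\ell^{m-d}(\chi_0+\ell^2)^d=0 .$$

On the other hand, $\chi=4c_2(E)-c_1(E)^2$, and the determinant of the cohomology of $E$ along $\mathbb P^1$ is $\mathcal O(-\Theta)$. Grothendieck–Riemann–Roch therefore gives $\theta=4[\Theta]$ on the fibres of $\pi$. Since $\Theta|_Y$ is ample, $\int_Q\ell^m\theta^d>0$. This is a contradiction. ∎

## 5. Invariant varieties near the equilibrium

From now on put
$$\varepsilon=x^{-1/(2g+2)},\qquad\hbar=\varepsilon^{2g+3},\qquad v_k=\varepsilon^{k+2}u_k .$$
At $\varepsilon=0$ the $v_k$ are coordinates on $\mathcal M_1$. A subvariety of $\mathbb A^{2g}_{\mathbb K}$ *reaches* $\mathbf p$ if it has a $\mathbb K$-point whose coordinates $v$ tend to $\mathbf p$ as $\varepsilon\to0$.

**Proposition 6.** *Let $V\subset\mathbb A^{2g}_{\mathbb K}$ be irreducible and $D$-invariant, and suppose that it reaches $\mathbf p$. Then $\hat u\in V$ and $\dim V$ is even. If $V$ is smooth at $\hat u$, then $\dim V$ is $0$ or $2g$.*

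*Proof.* Choose $\tau=\varepsilon^{1/N}$ such that $V$ is defined over $\mathbb C((\tau))$, and write $\hbar=\tau^M$. Let $\mathcal V$ be the closure of $V$ in $\operatorname{Spec}\mathbb C[[\tau]][v]$. Its special fibre contains $\mathbf p$.

Let $\widehat{\mathcal O}$ be the completed local ring of the ambient space at $\mathbf p$. A *branch* is a minimal prime of the ideal of $\mathcal V$ in $\widehat{\mathcal O}$. There are finitely many branches. Each has dimension $\dim V+1$, does not contain $\tau$, and is stable under $\delta=\varepsilon D$. Here $\delta\equiv X\pmod\tau$, and $\delta\tau$ is a nonzero constant times $\hbar\tau$.

**Step 1: weights.** Take the Jordan decomposition of $\delta$ on $\widehat{\mathcal O}$. By §2.2 there are coordinates $\tau,\xi_j,\eta_j$ that are eigenvectors of its semisimple part, with eigenvalues $0,\,2\kappa_j,\,-2\kappa_j$. By Lemma 2, each eigenspace is a monomial times the ring
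$$\mathcal O_0=\mathbb C[[\tau,\xi_1\eta_1,\dots,\xi_g\eta_g]].$$
Every $\delta$-stable ideal is stable under the semisimple part, so it is generated by eigenvectors.

Since $\delta$ preserves the eigenspaces, the ideals $(\xi_j)$ and $(\eta_j)$ are stable. For $J\subset\{1,\dots,g\}$ put
$$\mathfrak e_J=(\xi_j,\eta_j:\ j\notin J).$$
The ideal $\mathfrak e_\emptyset$ defines a Puiseux solution, which is $\hat u$ by Lemma 1.

**Step 2: WKB first integrals.** Consider the Riccati equation
$$\partial_\lambda w=c-2aw-bw^2,\qquad\text{and put }\sigma=a+bw .$$
After rescaling $\lambda,a,b,c,w$ by their weights, where $w$ has weight one, the left side acquires a factor $\hbar$. Choose a local branch $y\ne0$ of $\sqrt h$ at $\varepsilon=0$. There is a unique power series solution in $\varepsilon$ with leading term
$$w_0=\frac{y-a}b=\frac c{y+a}.$$
Its coefficients are holomorphic in $(\lambda,v)$ wherever $w_0$ is. Likewise, the coefficients of $1/w$ are holomorphic wherever $1/w_0$ is.

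In the original variables, (1) shows that $\Delta=w'+w^2-(\lambda-u)$ satisfies $\partial_\lambda\Delta=-2\sigma\Delta$. Comparing leading powers of $\varepsilon$ gives $\Delta=0$. Then (1) gives $\sigma'=\partial_\lambda w$. So the periods of $\sigma\,d\lambda$ are first integrals.

Return to the rescaled variables, and write $\lambda=e+\zeta^2$. Let $C_j$ be a small circle around $\zeta=\kappa_j$, and choose $y$ close to $r(\lambda)\zeta$ on it. Near $\mathbf p$ define
$$\alpha_j=\frac1{2\pi i}\oint_{C_j}\sigma\,d\lambda,\qquad\nu_j=\alpha_j/\hbar .$$
Then $\delta\nu_j=0$. So $\delta\alpha_j$ is a constant multiple of $\hbar\alpha_j$, and therefore $\alpha_j\in\mathcal O_0$.

Modulo $\tau$ we have $\sigma=y$. The lowest-order term of $\alpha_j$ is then that of $h(\lambda_j)/(2\kappa_j\,\partial_\lambda r(\lambda_j))$. By §2.2 this is a nonzero multiple of $\xi_j\eta_j$. Hence $\mathcal O_0=\mathbb C[[\tau,\alpha_1,\dots,\alpha_g]]$.

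On this ring, $\delta$ is a nonzero constant times
$$\hbar\Big(\tau\partial_\tau+M\sum_j\alpha_j\partial_{\alpha_j}\Big).$$
So a stable prime of $\mathcal O_0$ that does not contain $\tau$ is weighted homogeneous. It is generated by elements $\hbar^{\deg F}F(\nu)$, with $F$ a polynomial over $\mathbb C$.

In particular, the prime $(\xi_j\eta_j)$ is generated by $\alpha_j-C\hbar$ for some constant $C$. We subtract this constant from $\nu_j$, so that $(\alpha_j)=(\xi_j\eta_j)$.

For a branch $\mathfrak p$, let $\mathcal A(\mathfrak p)\subset\mathbb C^g$ be the irreducible variety defined by all polynomial relations over $\mathbb C$ among $\nu_1,\dots,\nu_g$ modulo $\mathfrak p$. By the preceding paragraphs, $\mathcal A(\mathfrak p)$ determines $\mathfrak p\cap\mathcal O_0$.

**Step 3: a soliton shifts $\nu$.** Fix $j$, and put $r_j=r/(\lambda-\lambda_j)$. For $k\in\mathbb C$ define a point of $\mathcal M_1$ by
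$$a=r_j\,k(k^2-\kappa_j^2),\qquad b=r_j\,(\lambda-e-k^2),\qquad c=\frac{r^2(\lambda-e)-a^2}{b}.$$
Substitution shows that this curve is $X$-invariant, with $Xk=k^2-\kappa_j^2$. Both $k=\kappa_j$ and $k=-\kappa_j$ map to $\mathbf p$. By Step 1, the two formal germs are the $\xi_j$-axis and the $\eta_j$-axis in $\{\tau=0\}$, respectively. On this curve,
$$w_0=\zeta+\frac{k^2-\kappa_j^2}{\zeta+k}.$$

Move $k$ from $\kappa_j$ to $-\kappa_j$ so that the pole $\zeta=-k$ crosses $C_j$ once and meets no other circle. The coefficients of all the $\alpha_i$ continue analytically along this loop. During the crossing we shrink $C_j$ to keep the pole outside. In rescaled variables,
$$\sigma=\frac cw-a-\hbar\,\frac{\partial_\lambda w}w ,$$
so the residue of $\sigma\,d\lambda$ at that pole is exactly $\hbar$. Thus continuation around the loop sends $\nu$ to $\nu-\mathbf 1_j$, where $\mathbf 1_j$ is the $j$-th unit vector.

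We now prove:

> $(*)$ If $\xi_j\notin\mathfrak p$, there is a branch $\mathfrak p'$ with $\mathcal A(\mathfrak p')=\mathcal A(\mathfrak p)+\mathbf 1_j$. If $\eta_j\notin\mathfrak p$, there is one with $\mathcal A(\mathfrak p')=\mathcal A(\mathfrak p)-\mathbf 1_j$.

Suppose that $\xi_j\notin\mathfrak p$. An eigenvector that does not vanish on the $\xi_j$-axis is a unit times a power of $\xi_j$. So the branch contains this axis.

Let $\widetilde{\mathcal V}$ be the normalization of $\mathcal V$. By excellence, its completed local rings are domains, and its points over $\mathbf p$ correspond to the branches. The germ of the axis lifts, after ramification, through the point corresponding to $\mathfrak p$. Hence a finite cover of the $k$-line maps to the special fibre of $\widetilde{\mathcal V}$ through that point. So our loop lifts to a path from $\mathfrak p$ to some branch $\mathfrak p'$.

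It remains to check that relations are preserved along the path. Let $f=\hbar^{\deg F}F(\nu)$. Locally this is a series in $\tau$ with holomorphic coefficients. By normality, the analytic spaces $\widetilde{\mathcal V}\bmod\tau^n$ have no embedded components. So the support of $f\bmod\tau^n$ is a union of local components of the special fibre.

Suppose that a component lies in none of these supports. At each of its points, Krull's intersection theorem, applied after localizing along that component, shows that $f$ vanishes in the completed local domain. At a point of any of the supports, $f$ does not vanish in the completed local ring. So the set where $f$ vanishes in the completed local ring is open and closed.

Therefore $F(\nu)$ vanishes on $\mathfrak p$ if and only if $F(\nu-\mathbf 1_j)$ vanishes on $\mathfrak p'$. This proves the first half of $(*)$. The second half follows by reversing the loop.

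**Step 4: every branch is some $\mathfrak e_J$.** Given $\mathfrak p$, let $J$ be the set of indices $j$ for which $\xi_j\notin\mathfrak p$ or $\eta_j\notin\mathfrak p$.

Let $j\in J$, and suppose for instance that $\xi_j\notin\mathfrak p$. On a branch where $\nu_j\not\equiv0$, both $\xi_j$ and $\eta_j$ are nonzero. So we can repeat the shift by $+\mathbf 1_j$ indefinitely, unless $\nu_j$ is a constant negative integer on $\mathcal A(\mathfrak p)$. In that case we can repeat the shift by $-\mathbf 1_j$ indefinitely.

There are only finitely many branches. So $\mathcal A(\mathfrak p)$ is invariant under translation by a nonzero multiple of $\mathbf 1_j$. Being algebraic, it is invariant under $\mathbb C\mathbf 1_j$.

For $j\notin J$ we have $\nu_j=0$. Thus $\mathcal A(\mathfrak p)=\mathbb C^J$, and $\mathfrak p\cap\mathcal O_0=(\alpha_j:j\notin J)$. Since $\mathfrak p$ is prime and generated by eigenvectors, $\mathfrak p=\mathfrak e_J$.

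It follows that $\hat u\in V$ and that $\dim V=2n$, where $n=|J|$.

**Step 5: if $0<n<g$, every $J$ of size $n$ occurs.** Let $\Sigma$ be the weighted cone of pairs $(\rho,f)$ of monic polynomials, of degrees $g-n$ and $2n+1$, such that
$$\rho^2f=\lambda^{2g+1}+H_0\lambda^g+O(\lambda^{g-1}).$$
The first $g$ power sums of the roots of $\rho^2f$ vanish. Away from the vertex, Vandermonde's determinant therefore shows that there are at least $g+1$ distinct roots. Hence $\deg\gcd(\rho,f)\le n$.

The image of the differential of $(\rho,f)\mapsto\rho^2f$ consists of all multiples of $\rho\gcd(\rho,f)$ of degree at most $2g$. Since $\deg(\rho\gcd(\rho,f))\le g$, this image surjects onto the coefficients of $\lambda^g,\dots,\lambda^{2g}$.

Thus $\Sigma$ is a complete intersection of dimension $n+1\ge2$ that is smooth away from the vertex, and $H_0$ is a submersion there. It is connected and normal, hence irreducible.

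The smooth slice $\Sigma_1=\{H_0=1\}$ is also irreducible. Otherwise roots of unity would permute its components transitively, and $H_0$ would be a proper power in $\mathbb C(\Sigma)$. This is impossible, because $H_0$ has a simple zero along a divisor.

Let $T$ be the variety of quadruples $(\rho,\tilde a,\tilde b,\tilde c)$ such that

* $\deg\tilde a<n$, and $\tilde b,\tilde c$ are monic of degrees $n$ and $n+1$;
* $(\rho,f)\in\Sigma_1$, where $f=\tilde a^2+\tilde b\tilde c$.

Multiplication by $\rho$ maps $T$ to $\mathcal M_1$, and $X$ lifts to $T$. Let $T^\circ$ be the open set where $f$ is squarefree. It is a smooth family of affine Jacobians over an open subset of $\Sigma_1$ [13], so it is irreducible.

For $|J|=n$, let $\mathbf p_J\in T$ be the point over $\mathbf p$ with $\rho=\prod_{j\notin J}(\lambda-\lambda_j)$. Counting equations gives $\dim_{\mathbf p_J}T\ge2n$. The tangent map to $\mathcal M_1$ is injective, because $\rho$ and $\tilde b$ are coprime.

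For $j\notin J$, a vector in its image satisfies $\dot a(\lambda_j)=0$ and $\dot c(\lambda_j)=\kappa_j^2\dot b(\lambda_j)$. By (4), also $\dot b(\lambda_j)=0$. So $T$ is smooth of dimension $2n$ at $\mathbf p_J$. It embeds as an invariant germ with eigenvalues $\pm2\kappa_j$ for $j\in J$. By Lemma 2, this germ is defined by $(\tau)+\mathfrak e_J$.

On this germ $\alpha_j\not\equiv0$ for $j\in J$. So the double roots of $f$ split generically, and $\mathbf p_J$ lies in the closure of $T^\circ$.

By Step 4, the special fibre of $\mathcal V$ contains one of these germs. Since $T^\circ$ is irreducible, it contains all of them. By Step 4 again, every $\mathfrak e_J$ with $|J|=n$ is a branch.

Consequently, if $0<n<g$, the tangent space of $V$ at $\hat u$ contains every $\partial_{\xi_j}$ and every $\partial_{\eta_j}$. So $V$ is singular at $\hat u$. ∎

## 6. Proofs of the theorems

### 6.1. Theorem A over $\mathbb C(x)$

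Let $Z\subset\operatorname{Spec}R$ be a nonempty irreducible invariant subvariety of minimal dimension. The local flow of $D$ preserves its singular locus, so $Z$ is smooth.

By Proposition 5, $(\mathbf p,0)$ lies in the slice $\mathcal Z\cap\{H_0=1\}$. By homogeneity, $\{\varepsilon\ne0\}$ is dense in this slice. Parametrizing a curve through $(\mathbf p,0)$ by Puiseux series shows that a component $V$ of $Z_{\mathbb K}$ reaches $\mathbf p$.

This component is smooth. By Proposition 6 it contains $\hat u$, and it has dimension $0$ or $2g$. Dimension $0$ would make $\hat u$ algebraic, contrary to Lemma 1. So $Z=\operatorname{Spec}R$.

Hence every solution has transcendence degree $2g$ over $\mathbb C(x)$.

### 6.2. Two further lemmas

**Lemma 7.** *Let $u$ be a solution, and let $F$ be a differential field with $\mathbb C(x)\subset F\subset\overline{\mathbb C(x)\langle u\rangle}$. Then $F$ has transcendence degree $0$ or $2g$ over $\mathbb C(x)$.*

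*Proof.* By §6.1 there is a differential embedding of $\overline{\mathbb C(x)\langle u\rangle}$ in $\mathbb K$ that sends $u$ to $\hat u$. The locus of $\hat u$ over $\overline F$ is invariant. It is smooth at its generic point $\hat u$. Apply Proposition 6. ∎

**Lemma 8.** *For every differential field $K\supseteq\mathbb C(x)$, each element of $K(u_0,\dots,u_{2g-1})$ killed by $D$ lies in $K$.*

*Proof.* Otherwise its numerator or its denominator is a polynomial $\Psi\notin K$ that divides $D\Psi$. Give the coefficients weight zero. Then $D$ raises weights by at most one, and no variable has weight one. So $D\Psi\in K\Psi$.

Let $N_0\subset\mathbb C(x)[u_0,\dots,u_{2g-1}]$ be the space of polynomials of weight at most that of $\Psi$. Let $N_{i+1}$ be the kernel of the linear map induced by $D$ from $N_i$ to the space of polynomials modulo $N_i$. This sequence stabilizes at a finite-dimensional differential module $N$. Its construction commutes with extension of the differential field. So $\Psi\in N\otimes K$, and $N\neq\mathbb C(x)$.

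Over $\mathbb K$, the module $N/\mathbb C(x)$ has a submodule of rank one. So there is a polynomial $\Psi_1\notin\mathbb K$ with $D\Psi_1=q\Psi_1+f$, where $q,f\in\mathbb K$. Then $\Psi_2=\Psi_1-\Psi_1(\hat u)$ satisfies $D\Psi_2=q\Psi_2$.

Some component of $\{\Psi_2=0\}$ is therefore an invariant variety through $\hat u$ of odd dimension $2g-1$. This contradicts Proposition 6. ∎

### 6.3. Theorem A and Corollary C

We work in a large differentially closed field, over $A=\overline{\mathbb C(x)}$. We use two results from model theory.

* **(M1)** A minimal type is locally modular or non-orthogonal to the constants (Hrushovski–Sokolović; see [18]).
* **(M2)** Let $\operatorname{tp}(u/A)$ be stationary of finite rank. Suppose that $u\in\operatorname{acl}(Az)$ for every $z\in\operatorname{dcl}(Au)\setminus\operatorname{acl}(A)$. Then either the type is almost internal to a minimal type that is not locally modular, or $u$ is interalgebraic over $A$ with a tuple of independent realizations of a locally modular minimal type over $A$ (Moosa–Pillay [12, Prop. 2.3]).

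By §6.1, all solutions of $(P_{g,t})$ have the same type over $A$. By Lemma 8 this type is orthogonal to the constants. By Lemma 7 it satisfies the hypothesis of (M2).

The first alternative in (M2) is excluded by (M1). In the second, Lemma 7 shows that $u$ is algebraic over any one entry of the tuple. So the type is minimal. This is Theorem A. ∎

For Corollary C, suppose that $u\in K_r$ is a solution. Choose $i$ such that $u$ is algebraic over $K_{i+1}$ but not over $K_i$. By Theorem A, this step has transcendence degree at least $2g$, so it is strongly normal. Then $\operatorname{tp}(u/K_i)$ is almost internal to the constants. This contradicts the orthogonality just proved. ∎

### 6.4. Theorem B

Call solutions *independent* if they satisfy the conclusion of Theorem B.

**Lemma 9.** *Distinct Puiseux solutions of equations of the same order $2g$, with arbitrary parameters, are independent.*

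*Proof.* Let $w\in\mathbb K$ be a solution. Let $\Omega_w$ be the module of Kähler differentials of $\mathbb C(x)\langle w\rangle$ over $\mathbb C(x)$, tensored with $\mathbb K$. By §6.1 it is the differential module of the linearized operator. The recursion for $L_n$ shows that this operator is a constant multiple of
$$D^{2g}+(4g+2)\,w\,D^{2g-2}+\dots=\prod_{i=1}^{2g}(D-q_i),\qquad q_i\in\mathbb K.$$
The coefficient of $D^{2g-i}$ is $O(\varepsilon^{-i})$, so $q_i=O(\varepsilon^{-1})$. Comparing coefficients gives
$$\sum_iq_i^2=-(8g+4)\,w+O(\varepsilon^{2g+1}).$$
The composition factors of $\Omega_w$ determine the $q_i$ up to logarithmic derivatives, which are $O(\varepsilon^{2g+2})$. So they determine $w$ modulo $O(\varepsilon^{2g+1})$.

Suppose that $w$ and $\tilde w$, with parameters $t$ and $\tilde t$, agree to this order. Then $\Phi_t(w)$ and $\Phi_{\tilde t}(w)$ both equal $-x/2+o(1)$. So $t=\tilde t$. The two solutions have the same leading term, so $w=\tilde w$.

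Now let $w_1,\dots,w_n$ be a minimal dependent set. By Theorem A, omitting $w_1$ or omitting $w_2$ gives independent sets with the same algebraic closure. Taking Kähler differentials gives
$$\Omega_{w_2}\oplus\bigoplus_{i\ge3}\Omega_{w_i}\cong\Omega_{w_1}\oplus\bigoplus_{i\ge3}\Omega_{w_i}.$$
By the Jordan–Hölder theorem, $\Omega_{w_1}$ and $\Omega_{w_2}$ have the same composition factors. So $w_1=w_2$, a contradiction. ∎

We use two more results.

* **(M3)** For an irreducible algebraic differential equation of order greater than one, if any three distinct nonalgebraic solutions are independent, then so are any $n$ (Freitag–Jaoui–Moosa [9, Thm. A]).
* **(M4)** Non-orthogonal trivial minimal types over $A$ have realizations that are interalgebraic over $A$ [17, Cor. 2.5.5].

First fix one equation, and take one or two independent solutions. Since $g+1\ge2$, Lemmas 1 and 9 give a differential embedding in $\mathbb K$ of the algebraic closure of the differential field they generate. A further solution in that algebraic closure would contradict Lemma 9. By Theorem A, any three distinct solutions are therefore independent. By (M3), so are any $n$. In particular, the type of the equation is trivial.

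Next, suppose that the types of two different equations are non-orthogonal. By (M4) the equations have interalgebraic solutions, so they have the same order. These two solutions are distinct: a common solution would satisfy the difference of the equations, which has lower order. Embedding both in $\mathbb K$ contradicts Lemma 9.

So the types of different equations are pairwise orthogonal. Tuples of realizations of pairwise orthogonal types are mutually independent. This proves Theorem B. ∎
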